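\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fA}{\mathbf{A}}
\newcommand{\fC}{\mathbf{C}}
\newcommand{\fD}{\mathbf{D}}
\newcommand{\fE}{\mathbf{E}}
\newcommand{\fS}{\mathbf{S}}
\newcommand{\tA}{\widetilde{\mathbf{A}}}
\newcommand{\tC}{\widetilde{\mathbf{C}}}
\newcommand{\tS}{\widetilde{\mathbf{S}}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\BdR}{\mathbb{B}_{\mathrm{dR}}}
\newcommand{\NdR}{\mathbf{N}_{\mathrm{dR}}}
\newcommand{\isom}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Bun}{Bun}
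\DeclareMathOperator{\DE}{DE}
\DeclareMathOperator{\MIC}{MIC}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{mainrmk}[mainthm]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{notation}[proposition]{Notation}
\numberwithin{equation}{section}

\title[Decompletion and global $p$-adic differential equations]
{Decompletion of relative $(\varphi,\Gamma)$-modules and global $p$-adic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Diao, Moon and Yao attach \'etale $(\varphi,\Gamma)$-modules over imperfect period rings to local systems on an affinoid with a toric chart, and $p$-adic differential equations to the de Rham ones, assuming that the chart carries a (strongly) decompleting datum. We remove this assumption: every \'etale chart, toric or not, carries exactly one strongly decompleting datum. We show that all $(\varphi,\Gamma)$-modules over the perfect relative Robba ring, \'etale or not, descend uniquely to the imperfect one, with the same cohomology. It follows that the differential equations of different charts glue on any smooth rigid space. Together with the Hodge filtration they classify de Rham $(\varphi,\Gamma)$-modules, which extends a theorem of Berger to all dimensions.
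\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a complete discretely valued field $K$ of characteristic $0$ whose residue field is perfect of characteristic $p$. Two classical theorems turn Galois representations of $K$ into analytic objects on an annulus.
\begin{enumerate}
\item[(a)] By Fontaine \cite{Fon} and Cherbonnier--Colmez \cite{CC}, they are the same as overconvergent \'etale $(\varphi,\Gamma_K)$-modules.
\item[(b)] By Berger \cite{Ber02,Ber08}, a de Rham $(\varphi,\Gamma_K)$-module has a modification $\NdR$ that is a $p$-adic differential equation, and it can be rebuilt from $\NdR$ and the Hodge filtration.
\end{enumerate}

Diao, Moon and Yao \cite{DMY} recently extended (a), and the construction in (b), to higher dimensions. Call an \'etale morphism $h\colon X\to\D^d_K$ from an affinoid to the closed unit polydisk a \emph{chart} if its image avoids $T_1\cdots T_d=0$. Call it \emph{toric} if it is a composite of rational localizations and finite \'etale maps. Adjoining $p^n$-th roots of $1,T_1,\dots,T_d$ gives a tower $X_\infty=\varprojlim X_n$ with Galois group $\Gamma$, and perfect period rings $\tA^\dagger_X\subset\tC^\dagger_X$. In \cite{DMY}, imperfect subrings $\fA^\dagger_\Lambda\subset\fC^\dagger_\Lambda$ are specified by a datum $\Lambda$, subject to one of three increasingly strong lists of axioms: \emph{weakly decompleting}, \emph{decompleting}, \emph{strongly decompleting} (Definition~\ref{def:data}). For a toric chart with a decompleting datum, \cite[Theorem~1]{DMY} identifies $\Z_p$-local systems up to isogeny with \'etale $(\varphi,\Gamma)$-modules over $\fC^\dagger_\Lambda$. For a strongly decompleting datum, \cite[Theorem~2]{DMY} constructs $\NdR$.

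The axioms are verified there for polyannuli, certain punctured annuli, certain charts of good reduction, and their finite \'etale covers. Four problems remain (see \cite[\S\S1.2--1.4]{DMY}): the existence of data in general, their relation to the rings of Kedlaya--Liu and to locally analytic vectors, the descent of non-\'etale modules, and a construction of $\NdR$ that does not depend on a chart. We settle all four.

\begin{mainthm}\label{thm:data}
Let $h\colon X\to\D^d_K$ be any chart. Then $X_\infty$ is affinoid perfectoid, and the following hold.
\begin{enumerate}
\item There is exactly one strongly decompleting datum $(R_X,\fA_X)$ for $(X,h)$.
\item For small $r$ and closed intervals $I\subset(0,r]$, its period rings satisfy
\begin{gather}
\fA^r_X=\{z\in\tA^r_X : \theta(\varphi^{-n}(z))\in\cO(X_n)\text{ for all }n\ge-\log_p r\},\label{eq:KL}\\
(\tC^I_X)^{\Gamma\text{-}\mathrm{la}}=\textstyle\bigcup_{m\ge0}\varphi^{-m}(\fC_X^{I/p^m}).\label{eq:la}
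\end{gather}
\item Every weakly decompleting datum $\Lambda$ satisfies $\varphi^m(\fA_X)\subset\fA_\Lambda\subset\varphi^{-m}(\fA_X)$ for some $m$.
\end{enumerate}
\end{mainthm}

The next theorem strengthens \cite[Theorem~1]{DMY} in both hypothesis and conclusion.

\begin{mainthm}\label{thm:descent}
Let $h$ be any chart, let $\Lambda$ be any weakly decompleting datum (for instance the one in Theorem~\ref{thm:data}), and let $G\subset\Gamma$ be an open subgroup. Base change gives $\otimes$-equivalences
\[
\Mod^{(\varphi,G)}_{/\fA^\dagger_\Lambda}\isom\Mod^{(\varphi,G)}_{/\tA^\dagger_X},
\qquad
\Mod^{(\varphi,G)}_{/\fC^\dagger_\Lambda}\isom\Mod^{(\varphi,G)}_{/\tC^\dagger_X}
\]
between the categories of all finite projective $(\varphi,G)$-modules, and it preserves $(\varphi,G)$-cohomology. In particular $\Loc_{\Z_p}(X)\simeq\Mod^{(\varphi,\Gamma)}_{/\fA^\dagger_\Lambda}$, and the $\Q_p$-local systems on $X$, with or without a global lattice, are equivalent to the $(\varphi,\Gamma)$-modules over $\fC^\dagger_\Lambda$ of slope zero at every geometric point.
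\end{mainthm}

Now let $X$ be any smooth rigid space over $K$. Let $\Bun(X)$ be the category of vector bundles on the relative Fargues--Fontaine curve over $X$. It contains the $\Q_p$-local systems. Let $\DE(X)$ be the full subcategory of objects $\cN$ whose restriction to the divisor $\infty$ has the form $E_\cN\otimes\widehat{\cO}_X$ for a vector bundle $E_\cN$ on $X$. This definition involves no chart. In a chart, dividing the action of $\operatorname{Lie}\Gamma$ by Fontaine's period $t$ gives commuting derivations $\partial_0,\dots,\partial_d$ of $\fC^\dagger_X$. Let $\MIC^\varphi(\fC^\dagger_X)$ be the category of finite projective modules with an integrable connection for these derivations and a horizontal Frobenius structure.

\begin{mainthm}\label{thm:DE}
Let $X$ be a smooth rigid space over $K$.
\begin{enumerate}
\item If $X$ is given a chart, then $\DE(X_n)$ is equivalent to the category of $(\varphi,\Gamma_n)$-modules over $\fC^\dagger_X$ that are stable under $\partial_0,\dots,\partial_d$. Here $\Gamma_n=\operatorname{Gal}(X_\infty/X_n)$. Forgetting the group action gives an equivalence
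\[
\varinjlim_n\DE(X_n)\isom\MIC^\varphi(\fC^\dagger_X).
\]
\item An object $\cM$ of $\Bun(X)$ is de Rham if and only if it has a modification at $\infty$ that lies in $\DE(X)$. This modification $\NdR(\cM)$ is unique. It is compatible with tensor products and with pullback along every morphism of smooth rigid spaces.
\item Each $E_\cN$ has a canonical integrable connection. The functor $\NdR$ lifts to an equivalence from the de Rham objects of $\Bun(X)$ to the pairs $(\cN,\Fil)$, where $\cN\in\DE(X)$ and $\Fil$ is a Griffiths transverse filtration of $E_\cN$ by subbundles. The de Rham $\Q_p$-local systems correspond to the pairs whose associated object has slope zero at every geometric point.
\end{enumerate}
\end{mainthm}

\begin{mainrmk}
In a chart, part (2) says that a local system $\mathbb{L}$ is de Rham exactly when $D^\dagger_{\mathrm{rig}}(\mathbb{L})[1/t]$ contains a $(\varphi,\Gamma)$-lattice stable under the $\partial_i$, and that this lattice is unique. The operators of \cite[Theorem~2]{DMY} are unit multiples of the $\partial_i$. So that theorem holds for every chart, and the modules it produces are the local descriptions of one global object. At a classical point this object specializes to Berger's.
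\end{mainrmk}

\subsection{Related works}

The closest work is \cite{DMY}, from which we take the axioms and the idea of building $\NdR$ by Beauville--Laszlo gluing. Imperfect rings and overconvergence in the case of good reduction are due to Andreatta--Brinon \cite{AB}.

Formula \eqref{eq:KL} is the definition proposed by Kedlaya--Liu \cite[Definition~5.2.1]{KL2}. For these rings and toric towers, the descent of $(\varphi,\Gamma)$-modules is asserted in \cite[\S\S5, 7]{KL2}, so in that case the statement of Theorem~\ref{thm:descent} is theirs. The authors of \cite{DMY} report gaps in those arguments, ask whether \eqref{eq:KL} defines suitable rings, and treat non-\'etale descent as unknown. Our proof uses no result of \cite{KL2}, and it covers all charts and all weakly decompleting data. For $d=0$, formula \eqref{eq:la} is due to Berger \cite{Ber16}; see also Porat \cite{Por}.

Since \cite{DMY} appeared, Du \cite{Du} has constructed $\NdR$ on the unit torus, characterized it there as the unique lattice stable under $\partial_0$, and used it to prove a local monodromy theorem. Both papers reach other spaces through Achinger's finite \'etale projections \cite{Ach}, which require changing the chart. Chen--Liu--Wang--Yu--Zhu \cite{CLWYZ} prove decompletion over Robba rings for small representations of the geometric Galois group on semistable formal schemes. For smooth partially proper spaces over $\Q_p$, Hauck \cite{Hau} describes de Rham bundles through a syntomification stack. That description, and the de Rham stacks of \cite{ABLRS}, are stack-theoretic counterparts of Theorem~\ref{thm:DE}; we do not prove a comparison with them. Nor do we treat charts that meet $T_1\cdots T_d=0$.

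\subsection{Construction of the imperfect period rings}

The tilt of $X_\infty$ is the perfection of an affinoid that is \'etale over a polydisk in characteristic $p$. We lift a system of equations for this affinoid and solve it in $\tA^r_X$ by Newton's method. The solution generates $\fA^r_X$. The only loss in the estimates comes from the inverse of the Jacobian. For the norm $\lambda_s$ it is a factor $c^s$, which tends to $1$ as $s\to0$. Near the boundary, therefore, an arbitrary chart behaves like a torus.

This yields contracting homotopies of norm at most $2$ for $\Gamma_n$-cochains with values in the complement of the imperfect ring. Such a bound is enough to descend projective modules directly, without trivializing a local system modulo $p$, and this is why \'etaleness plays no role. The splitting along a $p$-basis, the inversion of $\gamma-1$ and the successive approximation of cocycles are the method of Tate and Sen, in the forms given in \cite{CC,BC,Ked,KL2,DLLZ}. Lifts with controlled norm are used in \cite{KL2,DMY}.

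\subsection{Outline of contents}

Section~\ref{sec:rings} constructs the rings, and Section~\ref{sec:Gamma} estimates the action of $\Gamma$. Theorems~\ref{thm:data}, \ref{thm:descent} and \ref{thm:DE} are proved in Sections~\ref{sec:data}, \ref{sec:descent} and \ref{sec:DE}. Appendix~\ref{app} supplies the one input needed for charts that are not toric.

\subsection{Notation and convention}

\begin{itemize}
\item Let $k$ be the residue field of $K$, let $K_0=W(k)[1/p]$ and $K_n=K(\zeta_{p^n})$, and let $\Gamma_K\subset\Z_p^\times$ be the cyclotomic Galois group. Put $\varepsilon=(1,\zeta_p,\dots)$, $\bar\pi=\varepsilon-1$, $\pi=[\varepsilon]-1$, $t=\log[\varepsilon]$, $q_n=\varphi^n(\pi)$ and $\xi_n=q_n/q_{n-1}$. The field of norms $\fE_K$ is finite separable over $\fE=k(\!(\bar\pi)\!)$, and $\fA_K$ is its usual Cohen ring.

\item For a chart, write $A_n=\cO(X_n)$, let $\widehat A_\infty$ be the completion of $\bigcup A_n$ for the spectral norm, and let $\tR$ be its tilt. We allow $d=0$ and usually drop the subscript $X$. Put $b_0=[\varepsilon]$ and $b_i=[T_i^\flat]$. An element $(a,\chi)$ of $\Gamma=\Z_p^d\rtimes\Gamma_K$ acts by $b_0\mapsto b_0^\chi$ and $b_i\mapsto b_0^{a_i}b_i$. A bar denotes reduction modulo $p$.

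\item Put $\lambda_s(\sum p^j[z_j])=\sup_j p^{-j}|z_j|^s$. The ring $\tA^r\subset W(\tR)$ is defined by $p^{-j}|z_j|^r\to0$. For $I=[r',r]$, the ring $\tC^I$ is the completion of $\tA^r[1/p]$ for $\max_{s\in I}\lambda_s=\max(\lambda_{r'},\lambda_r)$, and $\tC^r=\varprojlim_{r'}\tC^{[r',r]}$. A dagger denotes the union over $r>0$. All radii are rational. We have $\lambda_s\circ\varphi=\lambda_{ps}$. For $z\in\tA^r$ and $s\le r$,
\begin{equation}\label{eq:shrink}
\lambda_s(z)\le\lambda_r(z)^{s/r},\qquad\text{and}\qquad\lambda_s(z)\le p^{-1+s/r}\lambda_r(z)^{s/r}\ \text{ if }\bar z=0.
\end{equation}
Also
\begin{equation}\label{eq:pi}
\lambda_s(\pi/[\bar\pi]-1)<1\ \text{ for }s<1,\qquad\lambda_1(\pi)=|\bar\pi|=p^{-p/(p-1)}.
\end{equation}

\item The map $\theta_n=\theta\circ\varphi^{-n}$ sends $\tA^r$ (if $p^{-n}\le r$) and $\tC^I$ (if $p^{-n}\in I$) onto $\widehat A_\infty$, with kernel $(\xi_n)$. The quotient norm of $\lambda_{p^{-n}}$ is the spectral norm. The map $\theta_n$ lifts to a continuous map $\iota_n$ into $\BdR^+(X_\infty)$. See \cite[\S5]{KL1} and \cite[\S8.1]{DMY}.

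\item A $G$-module is a finite projective module with a continuous semilinear action of $G$, and $C^\bullet(G,-)$ denotes continuous cochains with the supremum norm. As in \cite{DMY}, a $(\varphi,G)$-module $M$ over a dagger ring comes from one, $M^r$, over the ring of some radius $r$. Its $(\varphi,G)$-cohomology is that of
\[
\varinjlim_r\operatorname{Cone}\big(\varphi-1\colon C^\bullet(G,M^r)\to C^\bullet(G,M^{r/p})\big)[-1].
\]

\item The constants $c\ge1$, $n_0\ge2$ and $r_0<1$ depend only on the chart. We enlarge $c,n_0$ and shrink $r_0$ finitely many times. We always assume $1+p^{n_0}\Z_p\subset\Gamma_K$.
\end{itemize}

\section{Imperfect period rings attached to a chart}\label{sec:rings}

In this section we recall the axioms of \cite{DMY} and construct a weakly decompleting datum for every chart.

\subsection{Decompleting data}

\begin{definition}[{\cite[\S\S5.1, 6.1, 8.1]{DMY}}]\label{def:data}
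Let $R_\Lambda\subset\tR$ be a closed $\fE_K$-subalgebra. Let $\fA_\Lambda\subset W(\tR)$ be a $p$-adically complete $\varphi$-stable $\fA_K$-subalgebra that reduces into $R_\Lambda$. Put $\fA^r_\Lambda=\fA_\Lambda\cap\tA^r$, and let $\fC^{[r',r]}_\Lambda$ and $\fC^r_\Lambda$ be the closures of $\fA^r_\Lambda[1/p]$ in $\tC^{[r',r]}$ and $\tC^r$. The pair $\Lambda=(R_\Lambda,\fA_\Lambda)$ is \emph{weakly decompleting} if the following hold for small $r$ and all $I\subset(0,r]$.
\begin{enumerate}
\item[(W1)] $R_\Lambda$ is affinoid over $\fE_K$, the module $\varphi^{-1}(R_\Lambda)$ is finite free over it, and $\bigcup_j\varphi^{-j}(R_\Lambda)$ is dense in $\tR$.
\item[(W2)] $\fA_\Lambda$ is $\Gamma$-stable and is the $p$-adic completion of $\fA^\dagger_\Lambda$, and $\fA^r_\Lambda$ is complete for $\lambda_r$.
\item[(W3)] $\fA^r_\Lambda/p=\fA_\Lambda/p=R_\Lambda$, and the quotient norm of $\lambda_r$ is equivalent to $|\cdot|^r$.
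\item[(W4)] $\fC^I_\Lambda$ is a reduced affinoid algebra over (a finite extension of) $K_0$.
\end{enumerate}
It is \emph{decompleting} if moreover:
\begin{enumerate}
\item[(D)] For every open $G\subset\Gamma$ there is a constant $C$ such that each $g\in C^q(G,\varphi^{-1}(R_\Lambda)/R_\Lambda)$ with $q\le1$ is within $C|\dd g|$ of a coboundary. The same holds for the finite \'etale $R_\Lambda$-algebra attached to any finite \'etale $X'\to X$.
\end{enumerate}
It is \emph{strongly decompleting} if, in addition, for small $r$ and $p^{-n}\le r$:
\begin{enumerate}
\item[(S1)] $\iota_n(\fA^r_\Lambda)\subset A_n[\![t,u_1,\dots,u_d]\!]$ inside $\cO\BdR^+(X_\infty)$, where $u_i=T_i-b_i$.
\item[(S2)] $\theta_n(\fA^r_\Lambda)=A_n$.
\item[(S3)] For large $n$ and $\gamma\in\Gamma_n$, the norm of $\gamma-1$ on $\fC_\Lambda^{[p^{-n},p^{-n}]}$ is at most a fixed constant less than $p^{-1/(p-1)}$.
\end{enumerate}
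\end{definition}

\subsection{Characteristic $p$}

\begin{proposition}\label{prop:R}
For every chart, $X_\infty$ is affinoid perfectoid, and $\tR$ is the completed perfection of an affinoid algebra $R$ that is \'etale over $\fE_K\langle\bar b_1,\dots,\bar b_d\rangle$. The subring $R\subset\tR$ is $\Gamma$-stable and functorial for maps of charts over $\D^d_K$. Its formation preserves open immersions and finite \'etale maps.
\end{proposition}

\begin{proof}
The tilt of the perfectoid polydisk is the completed perfection of $\D^d_{\fE_K}$. Tilting and completed perfection preserve rational subsets and finite \'etale covers \cite{Sch12}, \cite[Theorem~3.1.15]{KL1}. This gives $R$ for toric charts. For other charts, see Appendix~\ref{app}, which uses the main text only for toric charts. The remaining claims hold because $\Gamma$ acts on $\D^d_{\fE_K}$, and this space has the same \'etale site as its perfection \cite[Lemma~15.6]{Sch17}.
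\end{proof}

Let $\Sigma=(\Z[1/p]\cap[0,1))^{d+1}$, which we identify with $(\Q_p/\Z_p)^{d+1}$. Let $\Sigma_j$ be its $p^j$-torsion. Write $b^\alpha=\prod_{i=0}^db_i^{\alpha_i}$ for $\alpha\in\Sigma$.

\begin{lemma}\label{lem:charp}
Every $y\in\tR$ is uniquely a sum $\sum_\alpha y_\alpha\bar b^\alpha$ with $y_\alpha\in R$ tending to $0$, and $|y|\le\max|y_\alpha|\le c|y|$.
\end{lemma}

\begin{proof}
As $R$ is \'etale over $\fE\langle\bar b_1,\dots,\bar b_d\rangle$, the $\bar b^\alpha$ with $\alpha\in\Sigma_1$ form a basis of $\varphi^{-1}(R)$ over $R$. By the open mapping theorem the coordinates of $y$ have norm at most $c_1|y|$ for some $c_1\ge1$. For $\varphi^{-j-1}(R)$ over $\varphi^{-j}(R)$ the constant is then $c_1^{p^{-j}}$. The product of these constants converges. This proves the bound on $\bigcup_j\varphi^{-j}(R)$, and we pass to the completion.
\end{proof}

\subsection{Lifting bases}

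Let $\fD^r$ be the ring of Laurent series $\sum c_a\pi^a$ with $c_a\in W(k)$ and $|c_a||\bar\pi|^{ra}\to0$. Give it the norms $\lambda_s=\max|c_a||\bar\pi|^{sa}$. Let $\fD^I$ be the corresponding ring of functions on a closed annulus over $K_0$. For $r<1$ these rings map to $\tA^r$ and $\tC^I$ without increasing norms, by \eqref{eq:pi}.

A \emph{basis} of an $\fE$-Banach space $V$ is a family that induces a topological isomorphism $c_0(J,\fE)\cong V$, where $c_0$ denotes families tending to $0$. Since $\fE$ is discretely valued, bases exist, and a basis of a closed subspace extends to the whole space.

\begin{lemma}\label{lem:basis}
Let $(z_j)_{j\in J}$ be a bounded family in some $\tA^{r_1}$, $r_1<1$, that reduces to a basis of $\tR$. There is $C\ge1$ such that, for small $r$ and $I\subset(0,r]$, the map $\Phi((a_j))=\sum a_jz_j$ gives bijections
\[
c_0(J,\fD^r)\isom\tA^r,\qquad c_0(J,\fD^I)\isom\tC^I.
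\]
Both $\Phi$ and $\Phi^{-1}$ have norm at most $C^s$ for $\lambda_s$, where $s\le r$ or $s\in I$ respectively.
\end{lemma}

\begin{proof}
The bound for $\Phi$ follows from \eqref{eq:shrink}. Write $y\in\tR$ as $\sum_{j,a}y_{j,a}\bar\pi^a\bar z_j$ with $y_{j,a}\in k$, and put $\sigma(y)=(\sum_a[y_{j,a}]\pi^a)_j$. Then $\lambda_s(\sigma(y))\le C^s|y|^s$. The element $\Phi\sigma(y)-[y]$ is divisible by $p$ and has $\lambda_{r_1}$-norm $O(|y|^{r_1})$. By \eqref{eq:shrink}, there is $r$ such that
\[
\lambda_s(\Phi\sigma(y)-[y])\le p^{-1/2}|y|^s\qquad\text{for all }y\text{ and all }s\le r.
\]
For $z=\sum p^i[y_i]\in\tA^r$, put $\sigma(z)=\sum p^i\sigma(y_i)$. Then $\lambda_s(\sigma(z))\le C^s\lambda_s(z)$ and $\lambda_s(z-\Phi\sigma(z))\le p^{-1/2}\lambda_s(z)$. Iterating gives a preimage of $z$ that satisfies the required bound for all $s\le r$ at once.

The map $\Phi$ is injective modulo $p$, its source is $p$-adically separated, and its target has no $p$-torsion. So it is injective. For the second bijection, invert $p$ and complete.
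\end{proof}

\subsection{The canonical datum}

We will use the following consequence of \eqref{eq:shrink}. Suppose $\lambda_{r_1}(z)\le1$ and $\bar z$ is a unit with $|\bar z^{-1}|\le c$. Writing $z=[\bar z](1+[\bar z^{-1}](z-[\bar z]))$, we get
\begin{equation}\label{eq:unit}
z\in(\tA^r)^\times,\qquad\lambda_s(z^{-1})\le c^s\quad(s\le r),
\end{equation}
as soon as $r$ is small in terms of $r_1$ and $c$.

\begin{construction}\label{con:A}
By \cite[\S1.7]{Hub} there is a presentation
\[
R=\fE\langle Y_1,\dots,Y_d,Z_1,\dots,Z_\ell\rangle/(f_1,\dots,f_\ell),\qquad Y_i\mapsto\bar b_i,\quad Z_j\mapsto\bar x_j,
\]
with $\det(\partial f/\partial Z)\in R^\times$. Small changes of the $f_j$ give isomorphic algebras, so we may take $f_j\in k[\bar\pi,Y,Z]$. Choose lifts $F_j\in W(k)[\pi,Y,Z]$, and write $b=(b_1,\dots,b_d)$.

At the point $(\pi,b,[\bar x])$, which has coordinates in $W(\tR^\circ)$, we have $\lambda_r(F)\le p^{-1}$. By \eqref{eq:unit}, the Jacobian matrix $\mathcal J$ at this point satisfies $\lambda_{r_0}(\mathcal J^{-1})\le p^{1/4}$ for small $r_0$. Hence $z\mapsto z-\mathcal J^{-1}F(\pi,b,z)$ is a contraction on the set of lifts $z$ of $\bar x$ with $\lambda_{r_0}(z-[\bar x])\le p^{-3/4}$. Let $x\in(\tA^{r_0})^\ell$ be the fixed point. Then $F(\pi,b,x)=0$ and $\lambda_s(x)\le1$ for $s\le r_0$.

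For $r\le r_0$, let $\fA^r$ be the image of the evaluation map
\[
\ev\colon\fD^r\langle Y,Z\rangle\to\tA^r,\qquad Y\mapsto b,\quad Z\mapsto x.
\]
Let $\fA$ be the $p$-adic closure of $\fA^{r_0}$ in $W(\tR)$. Let $\fC^{[r',r]}$ be the closure of $\fA^r[1/p]$ in $\tC^{[r',r]}$.
\end{construction}

\begin{notation}
Let $r\le r_0$ and $I\subset(0,r]$. We write $\fS\subset\tS$ for one of the inclusions $\fA^r\subset\tA^r$, $\fC^I\subset\tC^I$ or $R\subset\tR$. In the last case $\lambda_s$ means $|\cdot|^s$. The parameter $s$ runs over $I$ in the second case and over $(0,r]$ otherwise. We write $\fS\{j\}$ for the ring obtained by dividing $r$ and $I$ by $p^j$.
\end{notation}

\begin{proposition}\label{prop:structure}\hfill
\begin{enumerate}
\item Every $z\in\tS$ is uniquely a sum $\sum_\alpha z_\alpha b^\alpha$ with $z_\alpha\in\fS$ tending to $0$, and
\[
\lambda_s(z)\le\max_\alpha\lambda_s(z_\alpha)\le c^s\lambda_s(z).
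\]
\item Every $z\in\fS$ is the value at $(b,x)$ of a convergent series $g$ in $Y,Z$, over $\fD^r$, $\fD^I$ or $\fE$ respectively, whose Gauss norms satisfy $\lambda_s(g)\le c^s\lambda_s(z)$.
\item We have $\fA\cap\tA^r=\fA^r$, and $(R,\fA)$ is weakly decompleting.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} For $\fS=R$, parts (1) and (2) follow from Lemma~\ref{lem:charp} and the open mapping theorem. Choose a basis of $R$ and a bounded family of preimages in $\fE\langle Y,Z\rangle$. Lift these by Teichm\"uller coefficients to $g_j\in\fD^{r_0}\langle Y,Z\rangle$, and put $y_j=\ev(g_j)$. By Lemma~\ref{lem:charp}, the family $(y_jb^\alpha)$ satisfies the hypothesis of Lemma~\ref{lem:basis}.

Let $V^r$ be the set of sums $\sum a_jy_j$ with $(a_j)\in c_0(J,\fD^r)$. Since $\sum a_jg_j$ converges, $V^r\subset\fA^r$. Conversely, the presentation of $R$ lets us write any $g\in\fD^r\langle Y,Z\rangle$ as $\sum a_jg_j+\sum h_iF_i+pg'$. So $\fA^r\subset V^r+p\fA^r$, and hence $\fA^r\subset V^r+p^i\tA^r$ for all $i$. The coordinates with $\alpha\ne0$ of an element of $\fA^r$ are therefore infinitely divisible by $p$, so they vanish. Thus $\fA^r=V^r$, and (1) and (2) follow from Lemma~\ref{lem:basis}.

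\textbf{Step 2.} By Step 1, $\fA^r$ is closed in $\tA^r$, and $\fA^r/p=R$ with the correct quotient norm. So $\fA$ is the $p$-adic completion of every $\fA^r$. An element of $\fA\cap\tA^r$ lies in $\fA^r+p^i\tA^r$ for all $i$, hence in $\fA^r$. By (2), $\fC^I$ is a quotient of the affinoid algebra $\fD^I\langle Y,Z\rangle$. It is reduced because its norm is power-multiplicative. Hensel's lemma and $\fE_K\subset R$ give $\fA_K\subset\fA$.

It remains to prove that $\fA$ is stable under $\sigma$, where $\sigma=\varphi$ or $\sigma\in\Gamma$. The elements $\sigma(\pi)^{\pm1}$ and $\sigma(b_i)$ lie in $\fA$. So $\sigma(x)$ solves a system with coefficients in $\fA$, its reduction lies in $R^\ell$, and the Jacobian is invertible there. Existence in Hensel's lemma for $\fA$ and uniqueness for $W(\tR)$ give $\sigma(x)\in\fA^\ell$. The ring $W(k)[\pi^{\pm1},b,x]$ is dense in $\fA^r$. Hence $\sigma(\fA^r)$ lies in the closed ring $\fA^{r/p}$, and $\sigma(\fA)\subset\fA$.
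\end{proof}

By (1), an element of $\fS$ that is a unit of $\tS$ is a unit of $\fS$. The group $\Gamma$ permutes the summands $\fS b^\alpha$ and preserves the order of $\alpha$ in $\Sigma$. Since $\varphi^j$ is bijective on the perfect rings and sends $\fS b^\alpha$ into $\fS\{j\}b^\beta$ for $\beta=p^j\alpha\in\Sigma$, we have
\begin{equation}\label{eq:layers}
\varphi^{-j}(\fS\{j\}\,b^\beta)=\bigoplus_{p^j\alpha=\beta}\fS\,b^\alpha .
\end{equation}
Put $\fS_m=\varphi^{-m}(\fS\{m\})=\bigoplus_{\alpha\in\Sigma_m}\fS b^\alpha$, and let $Q_m$ be the closed span of the other summands. Then $\tS=\fS_m\oplus Q_m$ is a $\Gamma$-stable decomposition of $\fS_m$-modules. We write $Q=Q_0$.

\section{The action of $\Gamma$}\label{sec:Gamma}

The goal of this section is to contract the complex $C^\bullet(\Gamma_n,Q)$ with control on norms.

\subsection{An estimate on the imperfect rings}

\begin{lemma}\label{lem:key}
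Let $n\ge n_0$, $\gamma\in\Gamma_n$ and $z\in\fS$. Then $(\gamma-1)z=q_nz'$ with $z'\in\fS$ and $\lambda_s(z')\le c^s\lambda_s(z)$.
\end{lemma}

\begin{proof}
If $z$ is $\pi$ or $b_i$, then $(\gamma-1)z\in q_n\Z_p[\![\pi]\!][b]$. For $\pi^{-1}$, use $(\gamma-1)\pi^{-1}=-(\gamma\pi-\pi)/(\pi\cdot\gamma\pi)$. Next, subtract the equations $F(\gamma\pi,\gamma b,\gamma x)=0$ and $F(\pi,b,x)=0$. This gives
\[
\mathcal J_\gamma\cdot(\gamma x-x)=q_nw,
\]
where $\mathcal J_\gamma$ is a matrix of divided differences of $F$ in $Z$. Both $\mathcal J_\gamma$ and $w$ have entries in $\fA^{r_0}$ of norm at most $1$. As $\gamma\to1$, the reduction of $\mathcal J_\gamma$ tends to $\partial f/\partial Z$. For large $n_0$, its determinant is thus a unit whose inverse is bounded uniformly in $\gamma\in\Gamma_{n_0}$. After shrinking $r_0$, \eqref{eq:unit} gives $\lambda_s(\mathcal J_\gamma^{-1})\le c^s$.

So for each generator $z\in\{\pi^{\pm1},b_i,x_j\}$ we have $\lambda_s(z')\le c^s$. The rule $(\gamma-1)(yz)=(\gamma y-y)z+\gamma(y)(\gamma z-z)$ then gives $\lambda_s(z')\le c^s|\bar\pi|^{as}$ for a monomial $z=\pi^ab^ex^f$, with a larger $c$ that does not depend on the monomial. Now sum over monomials, using Proposition~\ref{prop:structure}(2).
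\end{proof}

Enlarge $n_0$ so that $c|\bar\pi|^{(p-1)p^{n_0-1}}<1$.

\subsection{Contracting homotopies}

\begin{proposition}\label{prop:homotopy}
Let $n\ge n_0$ and $r\le\min(r_0,p^{-n})$. Let $L$ be $Q$, or $\fS b^\beta$ with $0\ne\beta\in\Sigma_1$. Then $C^\bullet(\Gamma_n,L)$ has an additive contracting homotopy of norm at most $C_n^s$ for $\lambda_s$ in every degree. The constant $C_n$ depends only on $n$ and the chart.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $L=\fS b^\beta$, normed for now by $\lambda_s$ of the coefficient. The group $\Gamma_n$ has topological generators $\gamma_0=(0,1+p^n)$ and $\gamma_i=(p^ne_i,1)$ for $1\le i\le d$, where $(e_i)$ is the standard basis of $\Z_p^d$. They satisfy $\gamma_0\gamma_i\gamma_0^{-1}=\gamma_i^{1+p^n}$, and
\[
\gamma_i(zb^\beta)=b_0^{p^n\beta_i}\gamma_i(z)\,b^\beta\qquad(0\le i\le d).
\]
Put $v_i=b_0^{p^n\beta_i}-1$ and $\rho=|\bar\pi|^{sp^{n-1}}$, so that $p^{-1}\le\rho<1$. If $\beta_i=0$, then $v_i=0$. Otherwise $v_i\in q_{n-1}\Z_p[\![\pi]\!]^\times$, so by \eqref{eq:pi} it is a unit of $\fS$ that multiplies norms by exactly $\rho$. Also $\lambda_s(q_n)=\rho^p$. By Lemma~\ref{lem:key} and the choice of $n_0$,
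\begin{equation}\label{eq:approx}
\|(\gamma_i-1)-v_i\|\le c^s\rho^p<\rho\quad\text{on }L.
\end{equation}

\textbf{Step 2.} Put $\delta_i=1+\gamma_i+\dots+\gamma_i^{p^n}$ for $i\ge1$. Consider the Koszul complex of $\gamma_1-1,\dots,\gamma_d-1$ on $L$. Let $\gamma_0'$ act on the summand indexed by $S\subset\{1,\dots,d\}$ as $(\prod_{i\in S}\delta_i^{-1})\gamma_0$. This is a chain map. The shifted cone $K^\bullet$ of $\gamma_0'-1$ is $\Hom_{\Gamma_n}(F_\bullet,L)$ for the usual finite free resolution $F_\bullet$ of $\Z_p$ over $\Z_p[\![\Gamma_n]\!]$.

Since $n\ge2$, we have $\delta_i-1\in(p,\gamma_i-1)^2$, and so $\|\delta_i-1\|\le\rho^2$. With \eqref{eq:approx}, this shows $\|\dd-\dd_0\|<\rho$, where $\dd$ is the differential of $K^\bullet$ and $\dd_0$ is the Koszul differential of the scalars $v_0,\dots,v_d$. Some $v_i$ is nonzero, so $\dd_0$ has a contracting homotopy $H_0$ of norm $\rho^{-1}$. The chain map $w=\dd H_0+H_0\dd$ satisfies $\|w-1\|<1$ for every $s$, so it is invertible. Then $H_0w^{-1}$ contracts $K^\bullet$ and has norm at most $\rho^{-1}$.

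\textbf{Step 3.} We have $C^\bullet(\Gamma_n,L)=\Hom^{\mathrm{cont}}_{\Gamma_n}(B_\bullet,L)$ for the completed bar resolution $B_\bullet$. The resolutions $B_\bullet$ and $F_\bullet$ consist of projective profinite modules, so they are homotopy equivalent. The norm of a cochain is the supremum of its values on the whole module $B_q$, and likewise for $F_q$. Hence the equivalences and the homotopies induce maps of norm at most $1$. So $C^\bullet(\Gamma_n,L)$ has a contracting homotopy of norm at most $\rho^{-1}$. Passing from the coefficient norm to $\lambda_s$ costs a factor $c^s$.

\textbf{Step 4.} By \eqref{eq:layers}, $Q$ is the completed direct sum of the modules $\varphi^{-j}(\fS\{j\}b^\beta)$ with $j\ge0$ and $0\ne\beta\in\Sigma_1$. Step 3 at the radius $s/p^j$ gives on each of them a homotopy of norm at most $(c|\bar\pi|^{-p^{n-1}})^{s/p^j}$. The projections onto these summands have norm at most $c^s$. So $C_n=c^2|\bar\pi|^{-p^{n-1}}$ works.
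\end{proof}

\begin{corollary}\label{cor:two}
Fix $n\ge n_0$, and let $\fS$ be $\fA^r$ or $\fC^I$ with its Banach norm. For all large $m$, the projections of $\tS$ onto $\fS_m$ and $Q_m$ have norm at most $2$, and $C^\bullet(\Gamma_n,Q_m)$ has a contracting homotopy $H$ of norm at most $2$.
\end{corollary}

\begin{proof}
Apply $\varphi^m$. The norms in question are at most $c^{r/p^m}$ and $C_n^{r/p^m}$.
\end{proof}

\section{Existence and uniqueness of strongly decompleting data}\label{sec:data}

This section proves Theorem~\ref{thm:data}, with $(R_X,\fA_X)=(R,\fA)$.

\subsection{Specialization to finite levels}

\begin{proposition}\label{prop:theta}
Let $n\ge n_0$ and $p^{-n}\le r\le r_0$. Then $\theta_n$ identifies $\fA^r/\xi_n$ with $A_n$, and likewise $\fC^I/\xi_n$ if $p^{-n}\in I$. Every $y\in\widehat A_\infty$ is uniquely a sum
\begin{equation}\label{eq:level}
y=\sum_\alpha y_\alpha\,\theta_n(b^\alpha)\quad\text{with }y_\alpha\in A_n\text{ tending to }0,\qquad\text{and}\qquad|y|\le\max|y_\alpha|\le c^{p^{-n}}|y|.
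\end{equation}
Formula \eqref{eq:KL} holds for $r\le\min(r_0,p^{-n_0})$.
\end{proposition}

\begin{proof}
Since $\theta_n(q_n)=0$, Lemma~\ref{lem:key} gives $\theta_n(\fS)\subset\widehat A_\infty^{\Gamma_n}$. The latter ring is $A_n$ by \cite[Corollary~6.19]{Sch13}. Reducing Proposition~\ref{prop:structure}(1) modulo $\xi_n$ shows that $\fS/\xi_n=\theta_n(\fS)$, and gives \eqref{eq:level} with $\theta_n(\fS)$ in place of $A_n$.

Let $y\in A_n$ and $j\ge1$. The part of its expansion in which $\alpha$ has order exactly $p^j$ is $\Gamma_n$-invariant, so it lies in $A_n$. But the $\theta_n(b^\alpha)$ with $\alpha\in\Sigma_j$ form a basis of $A_{n+j}$ over $A_n$. So this part is zero, and $y=y_0\in\theta_n(\fS)$.

Now let $z$ belong to the right side of \eqref{eq:KL}, and let $\alpha\ne0$. Then $\theta_n(z_\alpha)=0$ for all large $n$. Suppose $z_\alpha\ne0$, and write it as $p^iw$ with $\bar w\ne0$. Then $|\theta_n([\bar w])|=|\bar w|^{p^{-n}}$ tends to $1$, while $\limsup|\theta_n(w-[\bar w])|\le p^{-1}$ by \eqref{eq:shrink}. This is a contradiction, so $z\in\fA^r$.
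\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:data}(1)]
\textbf{Step 1.} (Condition (D).) We have $\varphi^{-1}(R)/R\cong\bigoplus_{0\ne\beta\in\Sigma_1}R\bar b^\beta$, with equivalent norms. Choose $n\ge n_0$ with $\Gamma_n\subset G$. Proposition~\ref{prop:homotopy} gives a constant $C\geq 1$ with
\[
|v|\le C\sup_{\gamma\in\Gamma_n}|(\gamma-1)v|,
\]
which is the case $q=0$. It also lets us change a $1$-cochain $g$ on $G$ by a coboundary so that $|g|\le C|\dd g|$ on $\Gamma_n$. Let $\sigma\in G$ and $\gamma\in\Gamma_n$. The group $\Gamma_n$ is normal, and up to errors of size $|\dd g|$,
\[
g(\gamma)+\gamma g(\sigma)\approx g(\gamma\sigma)\approx g(\sigma)+\sigma g(\sigma^{-1}\gamma\sigma).
\]
So $|(\gamma-1)g(\sigma)|\le C|\dd g|$, and hence $|g|\le C^2|\dd g|$. For a finite \'etale cover $X'$, the algebra in (D) is $R_{X'}$, and the same argument applies.

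\textbf{Step 2.} (Conditions (S1)--(S3).) Condition (S2) is Proposition~\ref{prop:theta}. By Lemma~\ref{lem:key} and \eqref{eq:pi}, the norm in (S3) is at most $c^{p^{-n}}p^{-p/(p-1)}$, which is less than $p^{-1/2}p^{-1/(p-1)}$ for large $n$.

For (S1), the ring $\mathcal B=A_n[\![t,u]\!]$ contains $\iota_n(b_i)=T_i^{1/p^n}(1-u_i/T_i)^{1/p^n}$ and the unit $\iota_n(\pi)=\zeta_{p^n}e^{t/p^n}-1$. So $\iota_n(x)$ solves a system over $\mathcal B$ with invertible Jacobian, and $\theta_n(x)\in A_n^\ell$. Hensel's lemma for the ideal $(t,u)$ gives $\iota_n(x)\in\mathcal B^\ell$. As $\mathcal B$ is closed in $\cO\BdR^+(X_\infty)$ \cite[\S8.1]{DMY}, it contains $\iota_n(\fA^r)$.

\textbf{Step 3.} (Uniqueness.) Let $\Lambda$ be strongly decompleting. By (S2) and \eqref{eq:KL}, $\fA^r_\Lambda\subset\fA^r$ for small $r$. It suffices to show $R_\Lambda=R$. Extend a basis $(\bar y_j)_{j\in J'}$ of $R_\Lambda$ to a basis $(\bar y_j)_{j\in J}$ of $R$. By (W3) there are bounded lifts $y_j\in\fA^r$ that lie in $\fA^r_\Lambda$ for $j\in J'$. Apply Lemma~\ref{lem:basis} to $(y_jb^\alpha)$, and shrink $r$ to some $p^{-n}$.

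Suppose $j\in J\setminus J'$, and let $\mu\colon\tA^r\to\fD^r$ be the coordinate of $y_j$. By (W2) and (W3), each element of $\fA^r_\Lambda$ is congruent modulo any power of $p$ to a convergent combination of the $y_i$ with $i\in J'$. So $\mu(\fA^r_\Lambda)=0$. By (S2), $y_j\in\fA^r_\Lambda+\xi_n\tA^r$. Applying $\mu$ gives $1\in\xi_n\fD^r$, which contradicts $\theta_n(\xi_n)=0$.
\end{proof}

\subsection{Locally analytic vectors and other data}

\begin{lemma}\label{lem:analytic}
Let $V$ be a $\Q_p$-Banach space with an action of an open subgroup of $\Gamma$ such that $\|\gamma-1\|\to0$ as $\gamma\to1$. Then every continuous equivariant linear map $V\to\tC^I$ has image in some $\fC^I_m$.
\end{lemma}

\begin{proof}
Choose $n\ge n_0$ with $\|\gamma-1\|\le1/4$ on $\Gamma_n$, and choose $m$ as in Corollary~\ref{cor:two}. Let $f$ be the $Q_m$-component of the map. From $f(v)=H\dd f(v)$ we get $\|f\|\le\frac12\|f\|$, so $f=0$.
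\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:data}(2) and (3)]
We have already proved \eqref{eq:KL}. Since $q_n\to0$ in $\fC^I$, Lemma~\ref{lem:key} shows that $\Gamma$ acts on $\fC^I$, and hence on each $\fC^I_m$, continuously for the operator norm. Such an action is locally analytic. For the converse, apply Lemma~\ref{lem:analytic} to the Banach space of $\Gamma_n$-analytic vectors in $\tC^I$. This proves \eqref{eq:la}.

Now let $\Lambda$ be weakly decompleting.

\textbf{Step 1.} By (W4), $\fC^{[r,r]}_\Lambda$ has finitely many power-bounded affinoid generators $z_j$. On this ring $\|\gamma-1\|=O(\max_j\|\gamma z_j-z_j\|)$, which tends to $0$. By Lemma~\ref{lem:analytic}, $\fA^r_\Lambda\subset\tA^r\cap\fC^{[r,r]}_m=\fA^r_m$ for some $m$. Completing $p$-adically gives $\fA_\Lambda\subset\fA':=\varphi^{-m}(\fA)$.

\textbf{Step 2.} The affinoid algebras $R_\Lambda\subset R':=\varphi^{-m}(R)$ have the same completed perfection. So the map on their canonical reductions is integral, and $R'$ is finite over $R_\Lambda$ \cite[6.3.5, Theorem~1]{BGR}. For the same reason the map is bijective on geometric points, so it is purely inseparable on function fields. Both rings are regular by Kunz's theorem. It follows that $\varphi^N(R')\subset R_\Lambda$ for large $N$, and that $R'$ is finite projective over $R_\Lambda$. Hence $\fA'$ is finite projective over $\fA_\Lambda$. Its rank $\varrho$ is a power of $p$ on each component, and we may assume $\varrho\le p^N$.

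\textbf{Step 3.} For $i\ge1$, the element $b_i$ is a unit of $\fA'$. Put $z_i=\operatorname{Nm}_{\fA'/\fA_\Lambda}(b_i)^{p^N/\varrho}$. As $b_0^{\Z_p}\subset\fA_\Lambda$, the group $\Gamma$ transforms $z_i$ by the same factors as $b_i^{p^N}$. So their ratio is a unit of $W(\tR^\Gamma)$. The perfect ring $\tR^\Gamma$ lies in $R$ by Proposition~\ref{prop:homotopy}, hence in $\varphi^N(R)\subset R_\Lambda$. Since $\fA_\Lambda$ is $p$-adically complete, it contains $W(\tR^\Gamma)$. Thus $\varphi^N(b_i)\in\fA_\Lambda$. Hensel's lemma now gives $\varphi^N(x)\in\fA_\Lambda^\ell$. By (W2) we get $\varphi^N(\fA^r)\subset\fA_\Lambda$, and so $\varphi^N(\fA)\subset\fA_\Lambda$.
\end{proof}

\section{Decompletion of relative $(\varphi,\Gamma)$-modules}\label{sec:descent}

We first descend modules with a group action over one Banach ring, and then add the Frobenius.

\subsection{Descending $G$-modules}

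\begin{proposition}\label{prop:descent}
Let $\fS$ be $\fA^r$ or $\fC^I$, and let $G\subset\Gamma$ be open.
\begin{enumerate}
\item If $M$ is a $G$-module over $\fS_{m_0}$, then $C^\bullet(G,M\otimes Q_m)$ is acyclic for all large $m$.
\item Base change is an equivalence $\varinjlim_m\Mod^G_{/\fS_m}\isom\Mod^G_{/\tS}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write a $G$-module as the image of an idempotent matrix $e$. Let $U_\gamma$ be the matrix obtained by letting $\gamma$ act on the columns of $e$. The action is then $v\mapsto U_\gamma\gamma(v)$, and
\begin{equation}\label{eq:cocycle}
U_{\gamma\sigma}=U_\gamma\gamma(U_\sigma),\qquad eU_\gamma=U_\gamma=U_\gamma\gamma(e),\qquad U_1=e.
\end{equation}
Given $\eta>0$, choose $n\ge n_0$ such that $\Gamma_n\subset G$, and such that $\|U_\gamma-e\|\le\eta$ and $\|\gamma(e)-e\|\le\eta$ on $\Gamma_n$. Then choose $m$ and $H$ as in Corollary~\ref{cor:two}. The constants in $O(\cdot)$ below depend only on $\|e\|$, and not on $\eta$, $n$ or $m$.

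\textbf{Step 1.} (Acyclicity.) View $M\otimes Q_m$ as the image of $e$ on column vectors over $Q_m$. Its differential $\dd_M$ differs from the entrywise differential $\dd$ by $O(\eta)$, and $\dd e-e\dd=O(\eta)$. Therefore
\[
\dd_M\circ eH+eH\circ\dd_M=1+O(\eta)
\]
on $C^\bullet(\Gamma_n,M\otimes Q_m)$. For small $\eta$ this null-homotopic chain map is invertible, so the complex is acyclic. The Hochschild--Serre spectral sequence for the finite group $G/\Gamma_n$ gives (1). Applied to internal Hom's, (1) gives full faithfulness in (2).

\textbf{Step 2.} (Setting up the descent.) Let $\widetilde M$ be a $G$-module over $\tS$. The union of the Banach rings $\fS_m$ is dense in $\tS$. So any idempotent matrix over $\tS$ is close to an idempotent over some $\fS_{m_0}$, and hence conjugate to it. We may thus assume that $e$ has entries in $\fS_{m_0}$, and take $m\ge m_0$.

On $\Gamma_n$, write $U=V+W$ with $V$ over $\fS_m$ and $W$ over $Q_m$. Put $\omega=\|W\|$. Then $\omega\le2\eta$, $V_\gamma=e+O(\eta)$, and $eW_\gamma=W_\gamma=W_\gamma\gamma(e)$. The $Q_m$-component of the first equation in \eqref{eq:cocycle} is
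\[
W_{\gamma\sigma}=W_\gamma\gamma(V_\sigma)+V_\gamma\gamma(W_\sigma)+O(\omega^2)=W_\gamma+\gamma(W_\sigma)+O(\eta\omega).
\]
In other words, $\dd W=O(\eta\omega)$.

\textbf{Step 3.} (Iteration.) Put $B=-e(HW)e$. Then $B=O(\omega)$. From $W=\dd HW+H\dd W$ and $eWe=W+O(\eta\omega)$, we get
\[
W_\gamma+\gamma(B)-B=O(\eta\omega).
\]
The matrix $g=e+B$ is an automorphism of $\widetilde M$, with inverse $e-B+O(\omega^2)$. The conjugated action has matrices
\[
U'_\gamma=g^{-1}U_\gamma\gamma(g)=U_\gamma+\gamma(B)-B+O(\eta\omega).
\]
So $U'=U+O(\omega)$, and the $Q_m$-component of $U'$ is $O(\eta\omega)$. If $\eta$ is small enough, we can repeat this with the same $n$ and $m$. At each step $\omega$ is at least halved, and $\|U-e\|$ stays $O(\eta)$ by the ultrametric inequality. The product of the automorphisms converges, and the limit of the $U$'s has entries in $\fS_m$. So $\widetilde M$ has a $\Gamma_n$-stable finite projective $\fS_m$-form $M$.

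\textbf{Step 4.} For $\sigma\in G$, the module $\sigma(M)$ is another such form. By full faithfulness for $\Gamma_n$, the two agree after enlarging $m$. As $G/\Gamma_n$ is finite, $M$ becomes $G$-stable for large $m$.
\end{proof}

\subsection{Adding the Frobenius}

We recall two gluing results. For small $r$, restriction identifies $\varphi$-modules over $\fC^r$ with $\varphi$-modules over $\fC^{[r/p,r]}$; this holds for any weakly decompleting datum \cite[Lemma~7.10 and Appendix~A]{DMY}. The same is true over the perfect rings, where these objects are also the vector bundles on the relative Fargues--Fontaine curve \cite[Theorem~6.3.12]{KL1}.

For a smooth rigid space $X$, an object of $\Bun(X)$ is a family of vector bundles on the Fargues--Fontaine curves of the affinoid perfectoid spaces over $X$, compatible with pullback. These bundles satisfy v-descent, and the objects of slope zero at every geometric point are the $\Q_p$-local systems \cite[Proposition~II.2.1, Corollary~II.2.20]{FS}. For a chart, descent along $X_\infty\to X_n$ gives
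\begin{equation}\label{eq:Bun}
\Bun(X_n)\simeq\Mod^{(\varphi,\Gamma_n)}_{/\tC^\dagger}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
\textbf{Step 1.} (The equivalences for $(R,\fA)$.) Fix a small $r$. Let $(\fS,\fS')$ be $(\fA^r,\fA^{r/p})$ or $(\fC^{[r/p,r]},\fC^{[r/p,r/p]})$. A $(\varphi,G)$-module of radius $r$ is a $G$-module over $\fS$, together with a $G$-isomorphism between its base changes along the two maps $\fS\to\fS'$ given by $\varphi$ and by restriction.

Through $\varphi^{-m}$, a module of radius $r/p^m$ is the same kind of object for $(\fS_m,\fS'_m)$. Shrinking the radius by $p$ is isomorphic to Frobenius pullback, so it corresponds to base change along $\fS_m\to\fS_{m+1}$. The equivalences now follow from Proposition~\ref{prop:descent}(2) for $\fS$ and for $\fS'$.

\textbf{Step 2.} (Cohomology.) It suffices to show that $C^\bullet(G,M^{r/p^m}\otimes Q)$ is acyclic for large $m$. For type $\fA$ this is Proposition~\ref{prop:descent}(1), transported by $\varphi^m$. For type $\fC$, the same proposition gives acyclicity over $I_j=[r/p^{j+1},r/p^j]$ and over $I_j\cap I_{j+1}$, for all large $j$. There is an exact sequence of Fr\'echet spaces
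\[
0\to M^{r/p^m}\otimes Q\to\prod_{j\ge m}M^{I_j}\otimes Q\to\prod_{j\ge m}M^{I_j\cap I_{j+1}}\otimes Q\to0,
\]
where each $Q$ is taken over the relevant interval. Indeed, $M$ is projective, and by Lemma~\ref{lem:basis} the sequence for $Q$ alone is the \v Cech sequence of a half-open annulus with coefficients in a Banach space. It remains exact after applying $C^\bullet(G,-)$, and the claim follows.

\textbf{Step 3.} (General $\Lambda$.) By Theorem~\ref{thm:data}(3), $\varphi^m$ maps the dagger rings of $\Lambda$ into those of $(R,\fA)$, and conversely. Both composites are $\varphi^{2m}$. Pullback by $\varphi$ is isomorphic to the identity functor, and $\varphi$ acts as the identity on $(\varphi,G)$-cohomology. So the statements for $\Lambda$ follow from those for $(R,\fA)$.

The assertion on $\Q_p$-local systems follows from \eqref{eq:Bun}. The one on $\Z_p$-local systems follows from Kedlaya--Liu's equivalence $\Loc_{\Z_p}(X)\simeq\Mod^{(\varphi,\Gamma)}_{/\tA^\dagger}$, which holds for any affinoid perfectoid $\Gamma$-torsor over $X$; see \cite[\S\S8.5, 9.3]{KL1} and \cite[\S4.4]{DMY}.
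\end{proof}

\section{Relative $p$-adic differential equations}\label{sec:DE}

In this section we prove Theorem~\ref{thm:DE}. We first work in a chart, and then pass to a general smooth space.

\subsection{Differential equations in a chart}

Let $M$ be a $(\varphi,G)$-module over $\fC^\dagger$. By Lemma~\ref{lem:key} and finite generation, $G$ acts on each $M^I$ continuously for the operator norm. So $\operatorname{Lie}\Gamma$ acts by bounded operators, and their exponentials give the action of an open subgroup. Let $\nabla_0$ be the derivative in $\chi$, and let $\nabla_i$ be the derivative in $a_i$. For $i,j\ge1$,
\[
[\nabla_0,\nabla_i]=\nabla_i,\qquad[\nabla_i,\nabla_j]=0,\qquad\nabla_0t=t,\qquad\nabla_it=0.
\]
Hence the operators $\partial_i=t^{-1}\nabla_i$ on $M[1/t]$ commute with each other and satisfy $\partial_i\varphi=p\varphi\partial_i$. Call $M$ \emph{regular} if it is stable under all $\partial_i$.

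For large $n$, $q_n$ is a unit multiple of $t$ in $\fD^I$. So Lemma~\ref{lem:key} shows that $\fC^\dagger$ is itself regular. Its derivations $\partial_i$ satisfy $\partial_ib_j=\delta_{ij}b_j$ for $0\le i,j\le d$. An object of $\MIC^\varphi(\fC^\dagger)$ is a $\varphi$-module with commuting operators $\partial_i$ that satisfy the Leibniz rule and $\partial_i\varphi=p\varphi\partial_i$.

For large $n$, put $I_n=[p^{-n},p^{-n}]$ and $M_n=M^{I_n}/t$. By Proposition~\ref{prop:theta}, $M_n$ is a finite projective $A_n$-module. Frobenius gives $M_n\otimes A_{n+1}\cong M_{n+1}$, and $M^I/t=\prod_{p^{-n}\in I}M_n$. Under \eqref{eq:Bun}, the restriction of the bundle to $\infty$ has sections $M_n\otimes\widehat A_\infty$ over $X_\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:DE}(1)]
By Theorem~\ref{thm:descent} and \eqref{eq:Bun}, $\Bun(X_m)$ is the category of $(\varphi,\Gamma_m)$-modules $M$ over $\fC^\dagger$.

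\textbf{Step 1.} Suppose $M$ is regular. Then $\operatorname{Lie}\Gamma$ kills $M_n$, so an open subgroup acts trivially on it. After increasing $n$, the group $\Gamma_n$ acts trivially on $M_n$. Galois descent along $A_m\to A_n$ gives $M_n=E\otimes_{A_m}A_n$ with $E=M_n^{\Gamma_m}$. So the bundle lies in $\DE(X_m)$.

\textbf{Step 2.} Conversely, suppose $M_n\otimes\widehat A_\infty=E\otimes_{A_m}\widehat A_\infty$ with $E$ fixed by $\Gamma_m$. We have
\[
M_n\otimes\widehat A_\infty=M_n\oplus(M^{I_n}\otimes Q)/t.
\]
Apply Proposition~\ref{prop:descent}(1), transported by Frobenius, to $M$ and to $tM$. For large $n$ it shows that the second summand has no $\Gamma_m$-invariants. So $E\subset M_n$. The map $E\otimes A_n\to M_n$ is a direct summand of an isomorphism, hence an isomorphism. Thus the $\nabla_i$ kill $M_n$ for all large $n$, and $M$ is regular.

\textbf{Step 3.} A horizontal $\varphi$-equivariant map of regular modules commutes with $\operatorname{Lie}\Gamma$. So it commutes with some $\Gamma_n$ over $[r/p,r]$, and hence everywhere. This proves full faithfulness in the colimit.

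Finally, let $N\in\MIC^\varphi(\fC^\dagger)$ be defined over $\fC^r$. The operators $t\partial_i$ give a representation of $\operatorname{Lie}\Gamma$ by bounded operators on $N^{[r/p,r]}$ and on $N^{[r/p,r/p]}$. For large $n$ they integrate to actions of $\Gamma_n$. These actions are semilinear by the Leibniz rule. They commute with $\varphi$ and with restriction, because the $t\partial_i$ do. By gluing, $N$ becomes a regular $(\varphi,\Gamma_n)$-module with the given connection.
\end{proof}

\subsection{Lattices and filtrations}

Now let $X$ be any smooth rigid space. The completion $\widehat\cM$ of $\cM\in\Bun(X)$ along $\infty$ is a $\BdR^+$-local system. By Beauville--Laszlo gluing, modifications of $\cM$ at $\infty$ correspond to \emph{lattices}, that is, $\BdR^+$-local systems that span $\widehat\cM[1/t]$.

Let $E$ be a vector bundle with an integrable connection and a Griffiths transverse filtration by subbundles. Put
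\[
\mathbb M(E,\Fil)=\Fil^0(E\otimes\cO\BdR)^{\nabla=0},
\]
and write $\mathbb M_0(E)$ when the filtration is trivial. By \cite[Theorem~7.6]{Sch13}, $\mathbb M$ is a fully faithful functor to $\BdR^+$-local systems. We call $\cM$ \emph{de Rham} if $\widehat\cM$ lies in its essential image. For local systems this is Scholze's definition.

The next proposition concerns only the completion along $\infty$, and we claim no novelty for it: compare \cite{LZ,GMW,Hau}. We include the proof, which is short with the imperfect rings at hand.

\begin{proposition}\label{prop:lattice}
Let $\cN\in\DE(X)$ and $E=E_\cN$.
\begin{enumerate}
\item There is a unique pair consisting of an integrable connection on $E$ and an isomorphism $\widehat\cN\cong\mathbb M_0(E)$ that is the identity modulo $t$.
\item The map $\Fil\mapsto\mathbb M(E,\Fil)$ is a bijection from Griffiths transverse filtrations of $E$ by subbundles to lattices in $\widehat\cN[1/t]$.
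\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness in (1) follows from the full faithfulness of $\mathbb M$, as does injectivity in (2). So we may assume that $X$ has a chart. Put $B=\BdR^+(X_\infty)$ and $\tau_i=(e_i,1)\in\Gamma$.

\textbf{Step 1.} (The explicit form of $\mathbb M$.) We have $\cO\BdR^+(X_\infty)=B[\![y_1,\dots,y_d]\!]$ with $y_i=\log(T_i/b_i)$ \cite[Proposition~6.10]{Sch13}. Setting $y=0$ gives a map $\sigma\colon A_0\to B$. Since $h$ is \'etale, $\sigma$ is the unique continuous $K_0$-algebra lift of $A_0\subset\widehat A_\infty$ with $\sigma(T_i)=b_i$.

Given a connection, let $D_i$ be the covariant derivative along $T_i\partial/\partial T_i$. Setting $y=0$ identifies $\mathbb M_0(E)(X_\infty)$ with $E\otimes_\sigma B$, and the inverse sends $v\in E$ to $\exp(-\sum y_iD_i)v$. As $\tau_i(y_i)=y_i-t$, the action of $\Gamma$ is as follows:
\begin{equation}\label{eq:action}
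\Gamma_K\text{ fixes }E,\qquad\tau_i(v)=\exp(tD_i)v\quad(v\in E).
\end{equation}
By Griffiths transversality, $\mathbb M(E,\Fil)(X_\infty)=\sum_j\Fil^jE\otimes_\sigma t^{-j}B$.

\textbf{Step 2.} (The connection.) Let $N$ be the regular module attached to $\cN$, and take $n$ so large that $N_n=E\otimes A_n$. Let $\widehat N$ be the $t$-adic completion of $N^{I_n}$. Through $\iota_n$ we view it inside $\widehat\cN(X_\infty)=\widehat N\otimes B$. From now on $t$ denotes the element of $B$.

The operator $\nabla_0$ acts on $t^j\widehat N/t^{j+1}\widehat N$ as $j$. So $\widehat N=\prod_{j\ge0}t^jN^0$, where $N^0=\ker\nabla_0$ maps isomorphically onto $N_n$. In this way $E\subset N^0$. For the trivial module, the resulting map $A_0\to B$ is a continuous lift that sends $T_i$ to $b_i$, so it equals $\sigma$. Hence $\widehat\cN(X_\infty)=E\otimes_\sigma B$.

For $i\ge1$, the operators $D_i=t^{-1}\nabla_i$ commute with $\nabla_0$ and with $\Gamma$. So they preserve $N^0$ and $E=N_n^\Gamma$, and they define an integrable connection on $E$. The group $\Gamma_K$ commutes with $\nabla_0$, so it fixes $E\subset N^0$. Conjugation by $\tau_i$ and conjugation by $\exp(\nabla_i)$ both send $\nabla_0$ to $\nabla_0-\nabla_i$; here the exponential converges $t$-adically. Thus $\exp(-\nabla_i)\tau_i$ preserves $N^0$. It agrees with $\tau_i$ modulo $t$, so it fixes $E$. This is \eqref{eq:action}, and (1) follows.

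\textbf{Step 3.} (Lattices.) A lattice gives a modification of $\cN$. By Theorem~\ref{thm:descent}, the modification comes from a $(\varphi,\Gamma)$-module $M$ over $\fC^\dagger$ with $t^aN\subset M\subset t^{-a}N$ for some $a$. Its completion $\widehat M$ is stable under $\nabla_0$, so
\[
\widehat M=\prod_jt^{-j}F^j
\]
for a decreasing filtration of $N^0\cong N_n$ by $A_n$-submodules. The module $F^j$ is the image of $t^j\widehat M\cap\widehat N$ in $N_n$, so it is $\Gamma$-stable. Hence $F^j=\Fil^jE\otimes A_n$ for a filtration of $E$.

The module $M_n\cong\bigoplus_jF^j/F^{j+1}$ is projective, so the $\Fil^jE$ are subbundles. Stability of $\widehat M$ under $\nabla_i=tD_i$ says that $D_i\Fil^j\subset\Fil^{j-1}$. By Step 1, the lattice is $\mathbb M(E,\Fil)$.
\end{proof}

\subsection{The global functor $\NdR$}

\begin{proof}[Proof of Theorem~\ref{thm:DE}(2) and (3)]
To a pair $(\cN,\Fil)$, attach the modification $\cM$ of $\cN$ given by the lattice $\mathbb M(E_\cN,\Fil)$. It is de Rham. Conversely, suppose $\widehat\cM=\mathbb M(E,\Fil)$. The modification of $\cM$ by $\mathbb M_0(E)$ lies in $\DE(X)$, because $\mathbb M_0(E)/t=E\otimes\widehat\cO_X$. So every de Rham object arises from a pair.

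A morphism $\cM\to\cM'$ between such objects is given on completions by a filtered horizontal map $E\to E'$, since $\mathbb M$ is fully faithful. It therefore respects the lattices $\mathbb M_0$, and it gives a morphism of pairs. In the other direction, a morphism of pairs is given on completions by a filtered horizontal map, so it respects the lattices $\mathbb M$. These constructions are inverse to each other, since they do not change the morphism away from $\infty$. This proves the equivalence in (3). The assertion on local systems follows by restricting to slope zero.

Suppose now that $\cM$ has a modification $\cN$ in $\DE(X)$. By Proposition~\ref{prop:lattice}(2), $\cM$ comes from a filtration on $E_\cN$, so it is de Rham. If $\cN'$ is a second such modification, the identity of $\cM$ identifies $\cN$ with $\cN'$, by full faithfulness. Finally, tensor products and pullbacks preserve modifications and the categories $\DE$. By uniqueness they commute with $\NdR$.
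\end{proof}

\appendix

\section{Charts that are not toric}\label{app}

We complete the proof of Proposition~\ref{prop:R}. A chart is locally toric \cite[Lemma~2.2.8]{Hub}. So there are $f_1,\dots,f_l\in A_0^\circ$ that generate the unit ideal of $A_0$ and such that $h$ is toric on each
\[
V_i=\{|f_j|\le|f_i|\text{ for all }j\}.
\]
It is then toric on all intersections $V_J$. The perfectoid spaces $Z_J$ attached to the $V_J$ glue to a perfectoid space $Z$. The affinoids $\Spa R_{V_J}$ glue to a rigid space $U$ that is \'etale over $\D^d_{\fE_K}$ and has perfection $Z^\flat$. We must show that $\widehat A_\infty$ is perfectoid and that $U$ is affinoid.

Write $\check C^\bullet$ for the \v Cech complex of this cover. On functions on $V_{J,n}$, $Z_J$ and $Z_J^\flat$, consider the weighted norms
\[
\|g\|_m=\sup_z\frac{|g(z)|}{\max_i|f_i(z)|^m}.
\]
Fix $a,p^\flat\in\widehat K_\infty^\flat$ with $p^{-1}=|p^\flat|<|a|<1$.

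\smallskip
\textbf{Step 1.} \emph{For some $m$, every cocycle $z$ of positive degree in $\check C^\bullet(\cO_Z)$ is $\dd y$ with $\|y\|_m\le|a|^{-1}\|z\|_m$.}

Let $\varpi_n$ be a uniformizer of $K_n$. Choose $n$ so large that \eqref{eq:level} holds on each $V_J$, with $c^{p^{-n}}|\varpi_n|^{-1}\le|a|^{-1}$. These decompositions are compatible with restriction. They are linear over the $f_i$, so the bounds in \eqref{eq:level} also hold for $\|\cdot\|_m$.

The rings $\cO(V_{J,n})^\circ$ are the sections of a coherent sheaf $\mathcal F$ on the blow-up of $\operatorname{Spf}A_n^\circ$ in $(f_1,\dots,f_l)$, namely the structure sheaf of its normalization. The unit balls of $\|\cdot\|_m$ are the sections of $\mathcal F(m)$. By Serre vanishing on this formal scheme \cite[\S5.2]{EGA}, their \v Cech complex is exact in positive degrees for large $m$. So each component $z_\alpha$ of $z$ is $\dd y_\alpha$ with $\|y_\alpha\|_m\le|\varpi_n|^{-1}\|z_\alpha\|_m$. Take $y=\sum y_\alpha\theta_n(b^\alpha)$.

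\smallskip
\textbf{Step 2.} \emph{The complex $\check C^\bullet(\cO_{Z^\flat})$ is exact in positive degrees.}

Let $P^\bullet\subset\check C^\bullet(\cO_Z)$ and $P_\flat^\bullet\subset\check C^\bullet(\cO_{Z^\flat})$ be the unit balls of $\|\cdot\|_m$. By \cite[Corollary~6.7]{Sch12}, there are units $g_i$ on $Z_i^\flat$ with $|g_i^\sharp|=|f_i|$ at every point. Hence $\sharp$ induces an isomorphism of complexes $P_\flat^\bullet/p^\flat\cong P^\bullet/p$.

Let $z\in P_\flat^q$ be a cocycle with $q\ge1$. Then $\|\dd z^\sharp\|_m\le p^{-1}$. Applying Step 1 twice, we write $z^\sharp=z'+\dd y$ with $\|z'\|_m\le(p|a|)^{-1}$ and $\|y\|_m\le|a|^{-1}$. So $(az)^\sharp$ is a coboundary in $P^\bullet/p$. This gives $az=\dd y_1+p^\flat z_1$ with $y_1,z_1\in P_\flat^\bullet$, and $z_1$ is again a cocycle. Since $|p^\flat/a|<1$, iteration shows that $z$ is a coboundary in $\check C^\bullet(\cO_{Z^\flat})$.

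\smallskip
\textbf{Step 3.} \emph{The ring $\widehat A_\infty$ is perfectoid.}

By Step 2 and the open mapping theorem, the higher cohomology of $\check C^\bullet(\cO^\circ_{Z^\flat})$ is killed by a power of $p^\flat$. Frobenius is bijective on this complex, so the higher cohomology is almost zero. The ring $\tR=\cO(Z^\flat)$ is perfect and uniform, hence perfectoid.

The map $\tR^{\sharp\circ}\to\check C^\bullet(\cO_Z^\circ)$ is therefore an almost quasi-isomorphism modulo $p$. All terms are $p$-adically complete and $p$-torsion free, so it is an almost quasi-isomorphism. Thus $\cO(Z)=\tR^\sharp$. Applying \eqref{eq:level} on each $V_J$ shows that $\bigcup A_n$ is dense in $\cO(Z)$. So $\widehat A_\infty=\cO(Z)$ is perfectoid, and $Z=\Spa\widehat A_\infty$.

\smallskip
\textbf{Step 4.} \emph{The space $U$ is affinoid.}

Put $R=\cO(U)$. Lemma~\ref{lem:charp} on each $V_J$ shows that $\tR$ is the completed direct sum of the $R\bar b^\alpha$. So the perfection of $R$ is dense in $\tR$, and $R$ is an $R$-linear direct summand of $\tR$.

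Refine our cover of $|U|=|\Spa\tR|$ by a standard rational cover $W_j=\{|w_i|\le|w_j|\text{ for all }i\}$. After approximating, raising to a $p$-power and scaling, we may assume $w_i\in R^\circ$ and $\sum w_iw_i'=\bar\pi^N$ for some $w_i'\in R^\circ$. Each $W_j$ is a rational subset of an affinoid in $U$, so it is affinoid.

The canonical reduction of $\cO(W_j)$ is a finitely generated $k$-algebra. It is integral over the image of $\tR^\circ[w_i/w_j]_i$, hence over that of $R^\circ[w_i/w_j]_i$. So there is a finite set $S\subset R^\circ$, containing the $w_i$ and $w_i'$, such that each of these reductions is finite over $k[S,w_i/w_j]_i$.

The functions in $S$ map $U$ to the affinoid $\{\sum w_iw_i'=\bar\pi^N\}$ in a polydisk over $\fE$. By \cite[6.3.5, Theorem~1]{BGR}, this map is finite over each member of the standard cover of the target defined by the $w_i$. So it is finite, and $U$ is affinoid. \qed

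\end{document}
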